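\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\newtheorem*{THMD}{Theorem D}
\newtheorem*{leeyang}{Lee--Yang Theorem}
\newtheorem*{hutch}{Hutchcroft's Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Lee--Yang Zeros for Long-Range Ising Models]{Limiting Measure of Lee--Yang Zeros for Long-Range Ising Models on $\Z^d$}
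\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limiting measure of Lee--Yang zeros for Ising ferromagnets on $\Z^d$ whose couplings are comparable to $|u-v|^{-s}$. For $d<s<2d$ we prove that at every positive temperature, including all temperatures above the critical one, this measure has a H\"older continuous density. Its support is a single arc, which moves continuously with the temperature and closes up exactly at the critical point. When $s$ is close enough to $d$ we prove that the density is positive throughout the interior of the arc. For these models, in every dimension, this establishes the whole of the description that is conjectured for the $\Z^d$ lattice. The main tool is an approximate renormalization formula: deleting the long bonds acts on the magnetization like a holomorphic change of the magnetic field, with an error controlled by the largest deleted coupling.
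\end{abstract}

\maketitle

\section{Introduction}

Lee and Yang \cite{LY} expressed the thermodynamics of an Ising ferromagnet through the density of the zeros of its partition function on the unit circle. They took the existence of this density for granted. It can fail: Chio, He, Ji, and Roeder \cite{CHJR} proved that for the Cayley Tree the limiting measure of zeros is not absolutely continuous. We prove that the density exists at all temperatures for ferromagnets on $\Z^d$ with power-law couplings, and we describe where it is positive.

The analysis of a tree rests on an exact recursion, and $\Z^d$ has none. Our substitute is the following approximate one. Call $K:\Z^d\to[0,\infty)$ an \emph{interaction} if it is even and summable and $K(0)=0$. The magnetization of an interaction is a holomorphic function of the field $h$ in the half-plane $\HH=\{\re h>0\}$.

\begin{proposition}\label{PROP:SUB}
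Let $\tilde K\le K$ be distinct interactions with magnetizations $\tilde m$ and $m$. Put $\tau=\|K-\tilde K\|_1$ and $\epsilon=\|K-\tilde K\|_\infty$. There is a holomorphic map $\omega:\HH\to\HH$ such that, for all $h\in\HH$,
\begin{equation}\label{EQ:SUB}
|\omega(h)-h-\tau m(h)|\le\frac{4\epsilon}{\re h}
\qquad\text{and}\qquad
|\omega(h)-h-\tau \tilde m(\omega(h))|\le\frac{4\epsilon}{\re h}.
\end{equation}
\end{proposition}

\noindent
Informally, $m(h)\approx\tilde m(h+\tau m(h))$. Nothing is assumed about $\tilde K$, so the formula applies at any temperature. After some background, the results are stated in Section~\ref{SEC:RESULTS}.

\subsection{Lee--Yang Zeros}
Let $V$ be a finite set with couplings $K_{uv}\ge0$ and complex fields $h_v$. The partition function is
\[
Z_V=\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\sum_{\{u,v\}\subset V}K_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big),
\]
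and $\langle\,\cdot\,\rangle$ denotes the corresponding normalized average.

\begin{leeyang}[\cite{LY}]
If $\re h_v>0$ for all $v\in V$, then $Z_V\ne0$.
\end{leeyang}

\noindent
For a constant field $h$, the function $e^{-h|V|}Z_V$ is a polynomial of degree $|V|$ in $z=e^{-2h}$. By the theorem and spin-flip symmetry, its zeros lie on the unit circle $\T$, which we parameterize by $\phi=\operatorname{Arg}z\in[-\pi,\pi]$.

\subsection{Limiting Measure $\mu_\beta$}
Given an interaction $K$, take $K_{uv}=K(u-v)$ and let $V$ run through the cubes $[-n,n]^d\cap\Z^d$. Then $|V|^{-1}\log Z_V$ converges on $\HH$ to a holomorphic function $f$, and the normalized counting measures of the zeros converge weakly to an even probability measure $\mu$ on $\T$. The magnetization is
\begin{equation}\label{EQ:COTH}
m(h)=f'(h)=\int_\T\coth\Big(h-\frac{i\phi}{2}\Big)\,d\mu(\phi).
\end{equation}
Our models are $K=\beta J$, where $\beta$ is the inverse temperature, $d\ge1$, and $J$ is an interaction with
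\begin{equation}\label{EQ:POWER}
A^{-1}|v|^{-s}\le J(v)\le A|v|^{-s}\quad(v\ne0),\qquad d<s<2d.
\end{equation}
We write $\mu_\beta$ for the limiting measure. The spontaneous magnetization is $m^*(\beta)=\lim_{h\downarrow0}m(h)$, and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. One has $0<\beta_c<\infty$; for $d=1$ this is due to Dyson \cite{Dyson}.

\subsection{Conjectural Description of $\mu_\beta$}
The behavior expected for the nearest-neighbor model on $\Z^d$, $d\ge2$, is recorded in \cite[Section 1.3]{CHJR}; see also \cite[Section 1]{BLR}. In terms of $\beta$ it reads as follows.
\begin{itemize}
\item[(I)] For every $\beta>0$, the measure $\mu_\beta$ has a continuous density $\rho_\beta(\phi)$.
\item[(II)] For $\beta>\beta_c$, the density is positive on the whole circle.
\item[(III)] For $0<\beta\le\beta_c$, it is positive if $|\phi|>\phi_e(\beta)$ and zero otherwise. The function $\phi_e$ is continuous on $[0,\beta_c]$ and positive on $[0,\beta_c)$, with $\phi_e(0)=\pi$ and $\phi_e(\beta_c)=0$.
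\end{itemize}
For short-range models in low dimension the points $\pm\phi_e$ should be excepted from (I). The density of the nearest-neighbor chain is infinite there \cite{LY}, and the same is predicted for the square lattice \cite{KG,Cardy}.

\subsection{Earlier Work}
For the nearest-neighbor model, Biskup, Borgs, Chayes, Kleinwaks, and Koteck\'y \cite{BBCKK} obtained the density at sufficiently large $\beta$. For $\beta<\beta_c$, Ott's analyticity theorem \cite{Ott} yields an arc of zero mass around $\phi=0$; see Camia, Jiang, and Newman \cite{CJN}. Jiang and Newman \cite{JN} identify the limit of the first zero, and they point out that the existence of the density is an open problem.

Global descriptions have relied on an exact solution or an exact recursion. For the Curie--Weiss model, Kabluchko \cite{Kab} identified the limiting measure with the free unitary normal law. For the Diamond Hierarchical Lattice, Bleher, Lyubich, and Roeder \cite{BLR} proved absolute continuity, but there the support is the full circle at all temperatures. For the Cayley Tree \cite{CHJR} the support is as in (II) and (III), while (I) fails. The edge of the support for long-range chains was studied numerically by Glumac and Uzelac \cite{GU}.

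We know of no earlier proof that the density exists above the critical temperature for an Ising ferromagnet on $\Z^d$, $d\ge2$, whose bonds connect the lattice.

\subsection{Main Results}\label{SEC:RESULTS}
In all four theorems, $J$ satisfies \eqref{EQ:POWER}.

\begin{THMA}
For every $\beta>0$, the measure $\mu_\beta$ has a density $\rho_\beta$ that is H\"older continuous on $\T$ with every exponent
\[
\gamma<\frac{2d-s}{3s}.
\]
The magnetization extends to a H\"older continuous function on $\overline{\HH}$, and $\rho_\beta(\phi)=\frac1{2\pi}\re m(i\phi/2)$. The function $(\beta,\phi)\mapsto\rho_\beta(\phi)$ is continuous on $(0,\infty)\times\T$.
\end{THMA}

The proof uses only summability and the lower bound in \eqref{EQ:POWER}. The theorem covers, for instance, the nearest-neighbor interaction plus an arbitrarily small multiple of $|v|^{-s}$. When $d\ge3$ one may take $s>d+2$, so that $J$ has a finite second moment. Since $m^*(\beta)=2\pi\rho_\beta(0)$, the theorem also shows that the spontaneous magnetization is continuous at $\beta_c$. For reflection positive interactions, that fact is due to Aizenman, Duminil-Copin, and Sidoravicius \cite{ADS}.

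\begin{THMB}
There is a continuous function $\phi_e:[0,\infty)\to[0,\pi]$ such that
\[
\Supp(\mu_\beta)=\T\setminus(-\phi_e(\beta),\phi_e(\beta)).
\]
It satisfies $\phi_e(0)=\pi$, and $\phi_e(\beta)>0$ if and only if $\beta<\beta_c$.
\end{THMB}

By Theorems A and B, the density is positive on a dense open subset of this arc. The remaining two theorems rule out exceptional points.

\begin{THMC}
For $\beta>\beta_c$ and all $\phi\in\T$ we have $\rho_\beta(\phi)\ge m^*(\beta)/2\pi>0$.
\end{THMC}

\begin{THMD}
For every $d\ge1$ and $A\ge1$ there is $s_0>d$ with the following property. If $d<s<s_0$ and $0<\beta\le\beta_c$, then $\rho_\beta(\phi)>0$ if and only if $|\phi|>\phi_e(\beta)$. Consequently {\rm (I)}, {\rm (II)}, and {\rm (III)} all hold when $d<s<s_0$.
\end{THMD}

Wherever $\rho_\beta(\phi)>0$, the measure has pointwise dimension one, and the magnetization jumps by $4\pi\rho_\beta(\phi)$ as $z$ crosses the circle. On the Cayley Tree, by contrast, the pointwise dimension exceeds one at Lebesgue almost every point of the support \cite[Theorem C]{CHJR}.

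Two limitations should be stated. Our method does not give a density for the nearest-neighbor model itself. At $s=2d$, which includes the van der Waals decay $|v|^{-6}$ in three dimensions, it shows only that $\mu_\beta$ has Hausdorff dimension one (Remark~\ref{REM:BORDER}). Also, the number $s_0-d$ produced by the proof is very small. For $s_0\le s<2d$ and $\beta\le\beta_c$ we do not exclude a closed, nowhere dense set of zeros of $\rho_\beta$ inside the arc.

\subsection{Main technical difficulty}
Deleting the bonds longer than $R$ gives $\tau\asymp R^{d-s}$ and $\epsilon\asymp R^{-s}$ in Proposition~\ref{PROP:SUB}. The formula is accurate for $\re h\gg\sqrt\epsilon$, and it has a smoothing effect for $\re h\ll\tau$. These two ranges overlap precisely when $s<2d$, and this leads to Theorem~A.

Positivity is harder. Proposition~\ref{PROP:SUB} allows a small mass of zeros to leak into a gap each time new bonds are added, and leaks at infinitely many scales could produce a density with many zeros. To exclude this we show that, for an interaction of range $R$, a region of mass much less than $R^{-d}$ is in fact empty. The reason is that the limiting measure is very well approximated by the zeros on a finite torus, each of which carries a definite mass.

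The error $\epsilon\asymp R^{-s}$ is only slightly below this threshold, and the margin is lost because the gaps we must follow shrink as $R$ grows. The key step is Lemma~\ref{LEM:LEAK}, which bounds the leak by $\epsilon^{9/8}$. The gain comes from the fact that near a gap the truncated correlations are almost real.

\subsection{Connection with free probability and other methods}
That mean-field couplings evolve the magnetization by Burgers' equation is classical \cite{BZ}. Without its error terms, \eqref{EQ:SUB} is the subordination relation for free convolution with a semicircle law, and Lemma~\ref{LEM:CUBE} adapts Biane's regularity argument \cite{Biane}. Estimating errors along complex characteristics is a standard method for Dyson Brownian motion \cite{HL}, which von Soosten and Warzel \cite{vSW} applied scale by scale to ultrametric random operators.

The comparison of low-order Mayer coefficients on a torus and in infinite volume is in the spirit of Penrose and Lebowitz \cite{PL}. The way we use integrality resembles Oshikawa's filling constraint \cite{Osh}. The proof of Theorem~C transfers to complex fields an induction of Ding, Song, and Sun \cite{DSS}.

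\subsection{Plan for the paper}
Section~\ref{SEC:BASIC} derives the basic estimates and Proposition~\ref{PROP:SUB}, and Section~\ref{SEC:A} proves Theorem~A. Section~\ref{SEC:TORI} treats interactions of finite range. Section~\ref{SEC:GAPS} shows that gaps survive a change of the weak couplings. Theorems B, C, and D are proved in Sections~\ref{SEC:B}, \ref{SEC:C}, and \ref{SEC:D}. Appendix~\ref{SEC:APP} establishes two zero-free regions by standard methods.

\subsection{Basic Notations Used}
We write $h=x+iy$ and $\alpha=s-d$. The letters $C$ and $c$ denote positive constants that may change from line to line. A tilde or a subscript on an interaction is inherited by every object associated with it.

\section{Basic Estimates for the Magnetization}\label{SEC:BASIC}

Let $\nu$ be the $\pi$-periodic measure on $\R$, of mass one per period, that corresponds to $\mu$ under $\phi=2\theta$. From \eqref{EQ:COTH} and the partial fraction expansion of $\coth$,
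\begin{equation}\label{EQ:CAUCHY}
m(h)=\lim_{T\to\infty}\int_{-T}^T\frac{d\nu(\theta)}{h-i\theta},\qquad \tanh x\le\re m(h)\le|m(h)|\le\coth x.
\end{equation}
Two positive functions will be used throughout:
\begin{equation}\label{EQ:QW}
Q(h):=\frac{\re m(h)}{x}=\int\frac{d\nu(\theta)}{|h-i\theta|^2},\qquad
W(h):=Q(h)-\re m'(h)=2x^2\int\frac{d\nu(\theta)}{|h-i\theta|^4}.
\end{equation}
The integral formulas give $|m'|\le Q$, and
\begin{equation}\label{EQ:HARNACK}
Q(w)\le4Q(h)\quad\text{and}\quad W(w)\le36\,W(h)\qquad\text{if }|w-h|\le x/2.
\end{equation}
A \emph{gap} is an open interval of $\nu$-measure zero. If $y$ lies in a gap, the integrals define $m$ and $Q$ near $iy$, and $m(iy)$ is purely imaginary.

For real $h$, the value $f(h)$ is a Lipschitz function of $K\in\ell^1$. By Vitali's Theorem, $m$ depends continuously on $K$, locally uniformly on $\HH$, and hence $\mu$ is weakly continuous in $K$.

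For real $h>0$ the Gibbs state is unique \cite{Ruelle}. Therefore the finite-volume correlations converge, and their limits are continuous in $K$ and give the derivatives of $f$ with respect to $h$ and $K$; see \cite{Simon}. The finite-volume bound in the next proof and Vitali's Theorem extend these facts to all $h\in\HH$ for $\langle\sigma_0\rangle=m(h)$ and for
\[
\Gamma(v):=\langle\sigma_0\sigma_v\rangle-\langle\sigma_0\rangle\langle\sigma_v\rangle .
\]

\begin{lemma}\label{LEM:PICK}
For every interaction and every $h\in\HH$,
\[
\sum_v|\Gamma(v)|\le Q(h)\qquad\text{and}\qquad\sum_v|\im\Gamma(v)|\le\sqrt{2Q(h)W(h)}.
\]
\end{lemma}

\begin{proof}
Work in a finite set $V\ni0$ and write $Z_V=e^{h_0}Z_++e^{-h_0}Z_-$, according to the value of $\sigma_0$. If all other fields are in $\HH$, this is nonzero for every $h_0\in\HH$, so $|Z_-|\le|Z_+|$. Hence $\re\langle\sigma_0\rangle>0$ on $\HH^V$.

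Fix numbers $\xi_v$ of modulus one. For $|\zeta|<1$, let $g(\zeta)$ be the value of $\langle\sigma_0\rangle$ at the fields $h_v=h+2x\,\xi_v\zeta/(1-\xi_v\zeta)$, which lie in $\HH$. Since $\re g>0$, the Schwarz Lemma gives $|g'(0)|\le2\re g(0)$. Now $g'(0)=2x\sum_v\xi_v\Gamma_V(v)$, so a suitable choice of the $\xi_v$ gives
\[
\sum_v|\Gamma_V(v)|\le Q_V:=\frac{\re m_V(h)}{x},
\]
where $m_V(h)$ is $\langle\sigma_0\rangle$ at the constant field $h$.

Every complex number $\Gamma$ satisfies $|\im\Gamma|^2\le2|\Gamma|(|\Gamma|-\re\Gamma)$. Since $\sum_v\Gamma_V(v)=m_V'(h)$, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_v|\im\Gamma_V(v)|\Big)^2\le2Q_V\big(Q_V-\re m_V'(h)\big).
\]
Let $V$ increase to $\Z^d$ and apply Fatou's Lemma.
\end{proof}

Now let $K_0$ and $K_1$ be any two interactions, and put
\begin{equation}\label{EQ:TE}
K_\lambda=(1-\lambda)K_0+\lambda K_1,\qquad t=\sum_v\big(K_1(v)-K_0(v)\big),\qquad\epsilon=\|K_1-K_0\|_\infty .
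\end{equation}
Since $\langle\sigma_0\sigma_v\rangle=m^2+\Gamma(v)$, for $0\le\lambda\le1$ we have
\begin{equation}\label{EQ:HJ}
2\,\partial_\lambda f_\lambda=t\,m_\lambda^2+E_\lambda,\qquad E_\lambda:=\sum_v\big(K_1(v)-K_0(v)\big)\Gamma_\lambda(v).
\end{equation}
A \emph{characteristic} is a solution $h_\lambda=x_\lambda+iy_\lambda\in\HH$ of $\dot h_\lambda=-t\,m_\lambda(h_\lambda)$. It depends holomorphically on its starting point. Finally, define
\[
\NN(h):=\im f(h)-x\im m(h).
\]
We will see in Section~\ref{SEC:GAPS} that $\NN$ is a smoothed counting function for the zeros.

\begin{lemma}\label{LEM:CHAR}
There is an absolute constant $C$ such that, along any characteristic,
\[
\Big|\frac{d}{d\lambda}m_\lambda(h_\lambda)\Big|\le\frac{4\epsilon}{x_\lambda^2}\re m_\lambda(h_\lambda)
\qquad\text{and}\qquad
\Big|\frac{d}{d\lambda}\NN_\lambda(h_\lambda)\Big|\le C\epsilon\sqrt{Q_\lambda(h_\lambda)W_\lambda(h_\lambda)}.
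\]
\end{lemma}

\begin{proof}
By \eqref{EQ:HJ}, the derivatives of $m$ and $f$ along a characteristic are $\frac12E'$ and $\frac12(E-tm^2)$. Since $\dot x=-t\re m$, the derivative of $\NN$ is $\frac12(\im E-x\im E')$.

By Lemma~\ref{LEM:PICK} and \eqref{EQ:HARNACK}, on the disk of radius $x/2$ about $h$ we have $|E|\le4\epsilon Q(h)$ and $|\im E|\le C\epsilon\sqrt{Q(h)W(h)}$. Cauchy's estimate gives $|E'(h)|\le8\epsilon Q(h)/x$, which is the first claim. The gradient estimate for the harmonic function $\im E$ gives $x|E'(h)|\le C\epsilon\sqrt{Q(h)W(h)}$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:SUB}]
Take $K_0=K$ and $K_1=\tilde K$, so that $t=-\tau$. Along the characteristic starting at $h$ we have $\dot x_\lambda=\tau\re m_\lambda(h_\lambda)>0$. By \eqref{EQ:CAUCHY} its speed is bounded, so it exists up to $\lambda=1$. Set $\omega(h)=h_1$. By Lemma~\ref{LEM:CHAR}, the total variation of $\lambda\mapsto m_\lambda(h_\lambda)$ is at most
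\[
\frac{4\epsilon}{\tau}\int_0^1\frac{\dot x_\lambda}{x_\lambda^2}\,d\lambda\le\frac{4\epsilon}{\tau x}.
\]
This function begins at $m(h)$, ends at $\tilde m(\omega(h))$, and has average $(\omega(h)-h)/\tau$. Both inequalities follow.
\end{proof}

\section{Proof of Theorem A}\label{SEC:A}

The next two lemmas are in the setting of Proposition~\ref{PROP:SUB}. We write $\omega=\omega(h)$ and $X=\re\omega$.

\begin{lemma}\label{LEM:ONESIDED}
If $x^2\ge64\epsilon$, then
\begin{equation}\label{EQ:THREE}
1-\tau\tilde Q(\omega)\ge\frac{x}{2X},\qquad\tau|m'(h)|\le2+\frac{2}{|1-\tau\tilde m'(\omega)|},
\end{equation}
and
\begin{equation}\label{EQ:ONESIDED}
\re m'(h)\ge-\frac2\tau-\frac{32\epsilon}{x^3}\re m(h).
\end{equation}
\end{lemma}

\begin{proof}
Taking real parts in \eqref{EQ:SUB} gives $X(1-\tau\tilde Q(\omega))\ge x/2$ and $X\le2x+\tau\re m(h)$. The two expressions bounded in \eqref{EQ:SUB} are holomorphic in $h$, so by Cauchy's estimate their derivatives have modulus at most $16\epsilon/x^2$. Eliminating $\omega'(h)$ gives
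\[
\tau m'(h)=\frac{1+\delta_1}{1-\tau\tilde m'(\omega)}-1+\delta_2,\qquad|\delta_1|,|\delta_2|\le\frac{16\epsilon}{x^2}\le\frac14 .
\]
This proves \eqref{EQ:THREE}. Since $\tau|\tilde m'(\omega)|\le1-x/(2X)$, the number $1/(1-\tau\tilde m'(\omega))$ has real part at least $1/2$ and modulus at most $2X/x$. Hence $\tau\re m'(h)\ge-\frac34-32\epsilon X/x^3$, and the upper bound on $X$ gives \eqref{EQ:ONESIDED}.
\end{proof}

\begin{lemma}\label{LEM:CUBE}
Suppose that $\ell\ge16M\tau$ and that $\tilde\nu(I)\le M|I|$ for all intervals of length $|I|\ge\ell$. If $x^2\ge64\epsilon$, then, with an absolute constant $C$,
\[
\tau|m'(h)|\le C+C\Big(\frac{\tau M\ell}{x^2}\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
By \eqref{EQ:THREE} it suffices to bound from below
\[
\re\big(1-\tau\tilde m'(\omega)\big)=\big(1-\tau\tilde Q(\omega)\big)+\tau\tilde W(\omega).
\]
This is at least $1/2$ unless $\tilde Q(\omega)\ge1/(2\tau)$, which we now assume. Let $I$ be the interval of radius $\ell$ about $\im\omega$. Its complement contributes at most $\sum_{j\ge1}2M\ell/(j\ell)^2\le1/(4\tau)$ to the integral for $\tilde Q(\omega)$. So $I$ contributes at least $1/(4\tau)$. Since $\tilde\nu(I)\le2M\ell$, the Cauchy--Schwarz inequality and \eqref{EQ:QW} give $\tau\tilde W(\omega)\ge X^2/(16\tau M\ell)$. Therefore
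\[
\re\big(1-\tau\tilde m'(\omega)\big)\ge\frac{x}{2X}+\frac{X^2}{16\tau M\ell}\ge c\Big(\frac{x^2}{\tau M\ell}\Big)^{1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $K$ be any interaction with $K(v)\ge\kappa|v|^{-s}$ for $v\neq0$, where $\kappa>0$. Since $s<2d$, we can fix $p$ with $\alpha<p<s/2$. Constants in this proof depend only on $d$, $s$, $p$, and $\kappa$. For each small $x>0$ put $R=x^{-1/p}$ and
\[
\tilde K(v)=K(v)-\kappa|v|^{-s}\mathbf 1_{\{|v|\ge R\}}.
\]
Then $\tau\asymp x^{\alpha/p}$ and $\epsilon\le\kappa x^{s/p}$. Thus $\tau^2\ge x^2\ge64\epsilon$ for all $x$ up to some $x_*>0$.

\emph{Step 1: $\re m$ is bounded.} By \eqref{EQ:ONESIDED}, for $0<x\le x_*$,
\[
\partial_x\re m(x+iy)\ge-Cx^{-\alpha/p}-Cx^{s/p-3}\re m(x+iy).
\]
Both powers of $x$ are integrable at $0$. Since $\re m\le\coth x_*$ for $x\ge x_*$, Gronwall's inequality gives a constant $M_0$ with $\re m\le M_0$ on $\HH$.

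\emph{Step 2: a bound for $\tilde\nu$.} Fix $x\le x_*$, and with it $\tilde K$ and the map $\omega$. Let $P$ be the half-plane $\{\re w\ge\tau\}$. By \eqref{EQ:SUB}, on $P$ the function $\omega(w)-w$ is bounded and $\re\tilde m(\omega(w))\le M_0+1$. On $\partial P$ we have $\re\omega\le(M_0+2)\tau$.

It follows that $\omega(P)$ meets the half-plane $\{\re w>(M_0+2)\tau\}$ in a nonempty set that is open and relatively closed. So $\omega(P)$ contains that half-plane, and $\re\tilde m\le M_0+1$ there. An interval $I$ with center $y$ satisfies $\tilde\nu(I)\le2|I|\re\tilde m(|I|+iy)$. Hence Lemma~\ref{LEM:CUBE} applies with $M=2M_0+2$ and $\ell=16M\tau$.

\emph{Step 3: conclusion.} The lemma gives
\[
x|m'(x+iy)|\le C(x/\tau)^{1/3}\le Cx^\gamma,\qquad\gamma:=\tfrac13(1-\alpha/p).
\]
For $x\ge x_*$ the derivative $m'$ is bounded. Join two nearby points $h,h'$ by moving a distance $|h-h'|$ to the right, across, and back. Integrating $m'$ along this path gives $|m(h)-m(h')|\le C|h-h'|^\gamma$. So $m$ extends to a $\gamma$-H\"older function on $\overline\HH$. As $p\uparrow s/2$, the exponent $\gamma$ tends to $(2d-s)/(3s)$.

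By \eqref{EQ:QW}, the function $\re m$ is $\pi$ times the Poisson integral of $\nu$. Therefore $d\nu=\pi^{-1}\re m(i\theta)\,d\theta$, which is the stated formula for the density. Finally, the H\"older bound is uniform for $\beta$ bounded away from $0$, and $m$ depends continuously on $\beta$ inside $\HH$. This gives the joint continuity.
\end{proof}

\begin{remark}\label{REM:BORDER}
\rm If $K(v)\ge\kappa|v|^{-2d}$, fix a small $\delta>0$ and choose $R$ so that $\tau\asymp\delta x$. Then $\epsilon\le C\delta^2x^2$, and \eqref{EQ:ONESIDED} gives $\re m\le C_\delta\,x^{-C\delta^2}$ for small $x$. Hence $\mu(I)\le C_\gamma|I|^\gamma$ for all arcs $I$ and all $\gamma<1$, so $\mu$ has Hausdorff dimension one.
\end{remark}

\section{Finite-Range Interactions and Tori}\label{SEC:TORI}

Throughout this section $K$ has \emph{range} $R$. By this we mean that $R$ is a positive integer and $K(v)=0$ for $|v|\ge R$. Put $b=\|K\|_1$. For $L\ge2R$, let $\mu^L$ be the normalized counting measure of the zeros for the torus $(\Z/L\Z)^d$, and let $\nu^L$ be its periodic lift. Both take values in $L^{-d}\Z$ on bounded sets.

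\begin{lemma}\label{LEM:MOMENTS}
If $L\ge2nR$, then $\mu^L$ and $\mu$ have the same Fourier coefficients up to order $n$. Consequently, for every $k$ and every smooth $\pi$-periodic function $\psi$,
\begin{equation}\label{EQ:JACKSON}
\Big|\int_{[0,\pi)}\psi\,d\nu^L-\int_{[0,\pi)}\psi\,d\nu\Big|\le C_k\,n^{-k}\|\psi^{(k)}\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Summing over the set $S$ of minus spins, the partition function of the torus is a nonvanishing factor times
\[
P(z)=\sum_S\big(e^{-2b}z\big)^{|S|}\prod_{\{u,v\}\subset S}e^{4K(u-v)}.
\]
The coefficient of $z^j$ in $L^{-d}\log P$ is $-j^{-1}\int e^{-ij\phi}\,d\mu^L$.

By Mayer's expansion, the same coefficient is a sum over $j$-tuples of sites, the first fixed at the origin, and over connected graphs on the tuple. An edge has weight $e^{4K(u-v)}-1$, or $-1$ if its two sites coincide. Only edges shorter than $R$ contribute, so for $j\le n$ no cycle winds around the torus. The sum therefore equals the corresponding sum on $\Z^d$. This is also the limit of the coefficients for cubes, since boundary terms are negligible.

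The estimate \eqref{EQ:JACKSON} follows from Jackson's theorem on approximation by trigonometric polynomials.
\end{proof}

\begin{proposition}\label{PROP:ARC}
There is $\phi_e(K)\in[0,\pi]$ such that $\Supp(\mu)=\T\setminus(-\phi_e(K),\phi_e(K))$.
\end{proposition}

\begin{proof}
Suppose that $\phi\in(0,\pi]$ is not in $\Supp(\mu)$. By \eqref{EQ:JACKSON}, a fixed neighborhood of $\pm\phi$ has $\mu^L$-measure $O(L^{-d-1})$. For large $L$ it therefore contains no zero. When $L$ is odd, spin-flip symmetry makes $z=-1$ a zero. Thus $\phi\ne\pi$, which shows that $\pi\in\Supp(\mu)$.

Let $\lambda=\mu([-\phi,\phi])$. Apply \eqref{EQ:JACKSON} to a smooth function that equals the indicator of this arc outside the neighborhood above. We find that $\dist(L^d\lambda,\Z)\to0$ as $L\to\infty$. Taking the $d$-th difference in $L$ shows that $d!\,\lambda\in\Z$. Taking $L\equiv1$ modulo $d!$ then shows that $\lambda\in\Z$. Since $\pi\in\Supp(\mu)$ we have $\lambda<1$, so $\lambda=0$.
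\end{proof}

Put $D=17d/16$. Call $a\in(0,1]$ \emph{admissible} for $K$ if $a=1$ or $a\ge10\sqrt b$. This parameter keeps our estimates uniform at high temperature, where the support is short.

\begin{proposition}\label{PROP:LOWER}
There is $c=c(d)>0$ with the following property. If $a$ is admissible, $\theta_0\in\Supp(\nu)$, and $0<w\le a$, then
\[
\nu([\theta_0-w,\theta_0+w])\ge c\Big(\frac{w}{aR}\Big)^D .
\]
\end{proposition}

\begin{proof}
First let $a=1$, and put $k=17d$. For $j\ge0$ let $I_j$ be the closed interval of radius $w(1+2^{-j/2})/2$ about $\theta_0$. Let $I_j'$ be the concentric interval whose radius is midway between those of $I_j$ and $I_{j+1}$. Put $n_j=2^jn_0$ and $L_j=2n_jR$, where $n_0$ is chosen below. Applying \eqref{EQ:JACKSON} to cutoff functions gives
\[
\nu^{L_j}(I_j')\le\nu(I_j)+\delta_j,\qquad\nu(I_{j+1})\le\nu^{L_j}(I_j')+\delta_j,\qquad\delta_j:=C\big(wn_02^{j/2}\big)^{-k}.
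\]
Let $n_0$ be the least positive integer for which $\delta_0\le\frac13L_1^{-d}$. Then $\delta_j\le\frac13L_{j+1}^{-d}$ for all $j$, and $L_0\le C(R/w)^{k/(k-d)}$.

If $\nu(I_j)\le\frac13L_j^{-d}$, then $\nu^{L_j}(I_j')<L_j^{-d}$. So $\nu^{L_j}(I_j')=0$, and hence $\nu(I_{j+1})\le\frac13L_{j+1}^{-d}$. If this held for $j=0$, induction would show that $\nu$ vanishes on $[\theta_0-w/2,\theta_0+w/2]$, which is false. Therefore $\nu(I_0)>\frac13L_0^{-d}\ge c(w/R)^D$.

Now let $a<1$. By Lemma~\ref{LEM:HIGHT}, the measures $\nu^L$ and $\nu$ are supported where $|\cos\theta|\le a/2$. On the period $[0,\pi]$, change variables by $\cos\theta=a\cos\vartheta$. The image measures are supported in $[\pi/3,2\pi/3]$ and are symmetric about $\pi/2$. Since $\cos2j\vartheta$ is a polynomial of degree $j$ in $\cos2\theta$, their periodic extensions also satisfy Lemma~\ref{LEM:MOMENTS}. The argument above applies to them with radius $w/a$. Finally,
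\[
\Big|\frac{d\theta}{d\vartheta}\Big|=\frac{\sqrt{a^2-\cos^2\theta}}{\sin\theta}\le a,
\]
so the resulting $\vartheta$-interval corresponds to a subset of $[\theta_0-w,\theta_0+w]$.
\end{proof}

\section{Persistence of Gaps}\label{SEC:GAPS}

Let $K_0\neq K_1$ be interactions, with $t$ and $\epsilon$ as in \eqref{EQ:TE}. In this section we assume that
\begin{equation}\label{EQ:GAP}
(y-r,y+r)\text{ is a gap of }\nu_0,\qquad Q_0(iy)\le q,\qquad|t|\,q\le\tfrac1{100},
\end{equation}
and we define the real number $y'$ by $iy'=iy-t\,m_0(iy)$.

\begin{lemma}\label{LEM:LEAK}
There are absolute constants $c,C>0$ such that, if $\epsilon\le cr^2$, then
\[
\nu_1\big([y'-r/4,\,y'+r/4]\big)\le C\,qr^2\Big(\frac{\epsilon}{r^2}\Big)^{9/8}.
\]
\end{lemma}

\begin{proof}
Put $\delta=(\epsilon/r^2)^{1/8}$ and $\eta=\delta^3r$, so that $\epsilon=\delta^2\eta^2$. All implied constants below are absolute, and $\delta$ is small. Let $w^\pm=\eta+i(y\pm r/3)$, and let $U$ be the union of the two disks of radius $\eta/2$ about $w^\pm$.

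The set $U$ lies in the disk $|w-iy|\le r/2$. For $w$ in that disk and $\theta\in\Supp(\nu_0)$ we have $|w-i\theta|\ge|y-\theta|/2\ge r/2$. Hence $|m_0'|\le Q_0\le4q$ on the disk, and
\begin{equation}\label{EQ:ALMOSTREAL}
|m_0'(w)-Q_0(w)|\le\int\frac{2\re w}{|w-i\theta|^3}\,d\nu_0(\theta)=O(q\delta^3)\qquad\text{for }w\in U.
\end{equation}

\emph{Step 1: the characteristics are nearly straight.} Let $h_\lambda(w)$ be the characteristic starting at $w\in U$. As long as $x_\lambda\ge x_0/2$, Lemma~\ref{LEM:CHAR} bounds the logarithmic derivative of $\re m_\lambda(h_\lambda)$ by $64\delta^2$. So $\re m_\lambda(h_\lambda)\le8qx_0$, and $|x_\lambda-x_0|\le0.08\,x_0$ by \eqref{EQ:GAP}. The characteristic therefore exists and obeys these bounds for $0\le\lambda\le1$. Using Lemma~\ref{LEM:CHAR} again,
\begin{equation}\label{EQ:STRAIGHT}
m_\lambda(h_\lambda(w))=m_0(w)+O(q\eta\delta^2),\qquad h_\lambda(w)=w-\lambda t\,m_0(w)+O(\eta\delta^2).
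\end{equation}

\emph{Step 2: $\NN$ is nearly conserved.} Write $h_\lambda^\pm=h_\lambda(w^\pm)$. We first take real parts in \eqref{EQ:STRAIGHT}, and then differentiate \eqref{EQ:STRAIGHT} in $w$ by Cauchy's estimate. This gives
\[
Q_\lambda(h_\lambda^\pm)=\frac{Q_0(w^\pm)+O(q\delta^2)}{1-\lambda tQ_0(w^\pm)+O(\delta^2)},\qquad
m_\lambda'(h_\lambda^\pm)=\frac{m_0'(w^\pm)+O(q\delta^2)}{1-\lambda t\,m_0'(w^\pm)+O(\delta^2)}.
\]
By \eqref{EQ:ALMOSTREAL} these two quantities differ by $O(q\delta^2)$. Thus $Q_\lambda(h_\lambda^\pm)=O(q)$ and $W_\lambda(h_\lambda^\pm)=O(q\delta^2)$. The second estimate of Lemma~\ref{LEM:CHAR} now yields
\begin{equation}\label{EQ:CONSERVED}
\NN_1(h_1^\pm)=\NN_0(w^\pm)+O(\epsilon q\delta)=\NN_0(w^\pm)+O(qr^2\delta^9).
\end{equation}

\emph{Step 3: $\NN$ counts zeros.} Let $\Phi(u)=\arctan u+u/(1+u^2)$. This function is odd and $\Phi'(u)=2/(1+u^2)^2$, so $0<\pi/2-\Phi(u)\le u^{-3}$ for $u>0$. By \eqref{EQ:CAUCHY}, any two points $x^\pm+iy^\pm$ of $\HH$ satisfy
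\begin{equation}\label{EQ:COUNT}
\NN(x^++iy^+)-\NN(x^-+iy^-)=\int\Big[\Phi\Big(\frac{y^+-\theta}{x^+}\Big)-\Phi\Big(\frac{y^--\theta}{x^-}\Big)\Big]d\nu(\theta).
\end{equation}
For $\nu_0$ and the points $w^\pm$, the integrand is $O(\eta^3|y-\theta|^{-3})$ on the support. So the integral is $O(q\eta^3/r)=O(qr^2\delta^9)$. By \eqref{EQ:CONSERVED}, the integral is also $O(qr^2\delta^9)$ for $\nu_1$ and the points $x^\pm+iy^\pm:=h_1^\pm$.

For these points, Step 1 gives $|x^\pm-\eta|\le0.08\,\eta$. Since $|t|\,|m_0(w^\pm)-m_0(iy)|\le r/50$, it also gives $|y^\pm-(y'\pm r/3)|\le r/30$. In particular $y^+-y^-\ge0.6\,r$, and $[y^-,y^+]$ contains $[y'-r/4,y'+r/4]$. We divide the integral in \eqref{EQ:COUNT} into three parts.
\begin{itemize}
\item On $[y^-,y^+]$ the integrand is at least $\Phi(1)>1$.
\item At other points within distance $2r$ of this interval, the integrand is nonnegative. Indeed, the distances from such a point to the two endpoints have ratio at least $1.3$, while $x^+$ and $x^-$ have ratio less than $1.2$.
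\item At the remaining points the integrand is $O(\eta^3r^{-1}|h_1^+-i\theta|^{-2})$. They contribute $O(\eta^3r^{-1}Q_1(h_1^+))=O(qr^2\delta^9)$.
\end{itemize}
Therefore $\nu_1([y^-,y^+])=O(qr^2\delta^9)$.
\end{proof}

\begin{proposition}\label{PROP:PERSIST}
There is $c_1=c_1(d)>0$ with the following property. Assume \eqref{EQ:GAP}, let $K_1$ have range $R$, and let $a\ge r$ be admissible for $K_1$. If
\begin{equation}\label{EQ:SMALL}
\frac{\epsilon}{r^2}\le c_1\qquad\text{and}\qquad qr^2\Big(\frac{\epsilon}{r^2}\Big)^{9/8}\le c_1\Big(\frac{r}{aR}\Big)^D,
\end{equation}
then $(y'-r/5,\,y'+r/5)$ is a gap of $\nu_1$.
\end{proposition}

\begin{proof}
If this interval contained a point of $\Supp(\nu_1)$, then Proposition~\ref{PROP:LOWER} with $w=r/20$ would contradict Lemma~\ref{LEM:LEAK}, provided that $c_1$ is small enough.
\end{proof}

\section{Proof of Theorem B}\label{SEC:B}

Let $K=\beta J$ and $K^{(R)}(v)=K(v)\mathbf 1_{\{|v|<R\}}$. Denote by $S$ and $S^{(R)}$ the supports of the corresponding measures $\nu$.

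\begin{lemma}\label{LEM:HAUSDORFF}
As $R\to\infty$, the sets $S^{(R)}$ converge to $S$ in the Hausdorff metric, uniformly for $\beta$ in bounded sets.
\end{lemma}

\begin{proof}
Let $r=R^{-\gamma}$ with $\gamma=\min(\alpha/4,1/100)$. Let $(K_0,K_1)$ be either $(K,K^{(R)})$ or $(K^{(R)},K^{(2R)})$. In both cases $|t|\le CR^{-\alpha}$ and $\epsilon\le CR^{-d}$, and $K_1$ has range $2R$.

Suppose that $\dist(y,\Supp\nu_0)\ge r$. Then $Q_0(iy)\le q:=C/r^2$ and $|m_0(iy)|\le C/r$. For large $R$ we get \eqref{EQ:GAP} and $|y'-y|<r/5$. Since $\frac98(d-2\gamma)>D(1+\gamma)$, we also get \eqref{EQ:SMALL} with $a=1$. Proposition~\ref{PROP:PERSIST} shows that $y\notin\Supp(\nu_1)$.

Thus $S^{(R)}$ lies within distance $R^{-\gamma}$ of $S$, and $S^{(2R)}$ lies within distance $R^{-\gamma}$ of $S^{(R)}$. Iterating the second statement, every $S^{(2^jR)}$ lies within distance $CR^{-\gamma}$ of $S^{(R)}$. By weak convergence as $j\to\infty$, so does $S$.
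\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition~\ref{PROP:ARC} and Lemma~\ref{LEM:HAUSDORFF}, the support has the stated form, with
\begin{equation}\label{EQ:EDGE}
\phi_e(\beta)=\lim_{R\to\infty}\phi_e(K^{(R)})\qquad\text{locally uniformly in }\beta\ge0 .
\end{equation}
For fixed $R$, the set $S^{(R)}$ is continuous in $\beta$. Indeed, let $\beta_j\to\beta$. By weak convergence, every point of the support at $\beta$ is a limit of points of the supports at $\beta_j$. Conversely, by the uniform bound of Proposition~\ref{PROP:LOWER} with $a=1$, every accumulation point of those supports belongs to the support at $\beta$. So $\phi_e$ is continuous by \eqref{EQ:EDGE}.

At $\beta=0$ all zeros are at $z=-1$, so $\phi_e(0)=\pi$. For $\beta<\beta_c$, Lemma~\ref{LEM:SUBCRITICAL} gives $\phi_e(\beta)>0$. If $\phi_e(\beta)>0$, then $0$ lies in a gap, so $m^*(\beta)=\re m(0)=0$. Hence $\phi_e$ vanishes for $\beta>\beta_c$, and by continuity it vanishes at $\beta_c$.
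\end{proof}

\section{Proof of Theorem C}\label{SEC:C}

The induction below is that of \cite{DSS}, where it is used to compare real fields.

\begin{proposition}\label{PROP:COMPARE}
Consider a ferromagnet on a finite set $V$. If $\re h_v>g_v\ge0$ for all $v$, then $\re\langle\sigma_u\rangle_{\mathbf h}\ge\langle\sigma_u\rangle_{\mathbf g}$ for all $u$.
\end{proposition}

\begin{proof}
We use induction on $|V|$ and, for fixed $|V|$, on the number of nonzero $g_v$. The case $\mathbf g=0$ was shown in the proof of Lemma~\ref{LEM:PICK}. Otherwise choose $v$ with $g_v>0$, and let $\mathbf g^0$ be $\mathbf g$ with $g_v$ replaced by $0$.

Write $Z_V=e^{h_v}Z_++e^{-h_v}Z_-$ and $\varrho(\mathbf h)=Z_-/Z_+$. Here $Z_+\ne0$ by the Lee--Yang Theorem. Then
\begin{equation}\label{EQ:MOBIUS}
\langle\sigma_u\rangle_{\mathbf h}=\langle\sigma_u\rangle^+_{\mathbf h}+\frac{B_u(\mathbf h)}{e^{2h_v}+\varrho(\mathbf h)},\qquad
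\langle\sigma_v\rangle_{\mathbf h}=\frac{e^{2h_v}-\varrho(\mathbf h)}{e^{2h_v}+\varrho(\mathbf h)},
\end{equation}
where $\langle\,\cdot\,\rangle^+$ is the average with $\sigma_v$ fixed to $+1$. The quantities $\langle\sigma_u\rangle^+$, $B_u$, and $\varrho$ do not depend on $h_v$.

Apply the induction hypothesis for $\mathbf g^0$ to the spin $\sigma_v$, giving $e^{2h_v}$ the argument of $\varrho(\mathbf h)$ and letting its modulus decrease to $1$. This yields $|\varrho(\mathbf h)|\le\varrho(\mathbf g)$.

Return to the given $\mathbf h$ and put $\lambda=(1+\varrho(\mathbf g))/(e^{2g_v}+\varrho(\mathbf g))\in(0,1)$. Then
\[
\big|\lambda e^{2h_v}-(1-\lambda)\varrho(\mathbf h)\big|>\lambda e^{2g_v}-(1-\lambda)\varrho(\mathbf g)=1 .
\]
So there is $h_v^0\in\HH$ with $e^{2h_v^0}+\varrho(\mathbf h)=\lambda(e^{2h_v}+\varrho(\mathbf h))$. Let $\mathbf h^0$ be $\mathbf h$ with $h_v$ replaced by $h_v^0$. By \eqref{EQ:MOBIUS},
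\[
\langle\sigma_u\rangle_{\mathbf h}=(1-\lambda)\langle\sigma_u\rangle_{\mathbf h}^++\lambda\langle\sigma_u\rangle_{\mathbf h^0},\qquad
\langle\sigma_u\rangle_{\mathbf g}=(1-\lambda)\langle\sigma_u\rangle_{\mathbf g}^++\lambda\langle\sigma_u\rangle_{\mathbf g^0}.
\]
The last terms are compared by the induction hypothesis for $\mathbf g^0$. The first terms are equal if $u=v$. If $u\ne v$, they are compared by the hypothesis for $V\setminus\{v\}$, since fixing $\sigma_v=+1$ adds $K_{wv}\ge0$ to both $h_w$ and $g_w$.
\end{proof}

\begin{proof}[Proof of Theorem C]
In the infinite-volume limit, Proposition~\ref{PROP:COMPARE} gives $\re m(x+iy)\ge m(g)$ for $0<g<x$. Let $g\downarrow0$ and then $x\downarrow0$, and use the formula for $\rho_\beta$ in Theorem~A.
\end{proof}

\section{Proof of Theorem D}\label{SEC:D}

We trace a zero of the density back through the truncations of $K$. We show by induction that it lies in a gap at every stage, and conclude that it is not beyond the edge.

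Let $K=\beta J$ and $b=\|K\|_1$, and assume for now that $0<b\le2$. Fix $N=2^{160}$, and for $n\ge0$ put
\[
K_n=K^{(N^n)},\qquad\tau_n=\|K-K_n\|_1,\qquad\epsilon_n=\|K-K_n\|_\infty,\qquad t_n=\tau_n-\tau_{n+1}.
\]
Thus $K_0=0$ and $\tau_0=b$. For $0<\alpha<1$ and $R\ge1$ we have, with constants depending only on $d$,
\[
\sum_{|v|\ge R}|v|^{-s}\ge\frac{c\,R^{-\alpha}}{\alpha},\qquad\sum_{R\le|v|<NR}|v|^{-s}\le CR^{-\alpha}.
\]
Hence, given $\delta\in(0,1/200]$, there is $s_0=s_0(d,A,\delta)\in(d,d+1)$ such that for $s<s_0$ and all $n$,
\begin{equation}\label{EQ:SCALES}
\epsilon_n\le\delta\,bN^{-dn},\qquad t_n\le\delta\,\tau_n,\qquad\text{and so}\qquad2^{-n}b\le\tau_n\le b .
\end{equation}
We will choose $\delta$ depending only on $d$. Put $r_n=8^{-n}\sqrt b/2$.

Suppose that $\rho_\beta(2\theta)=0$. By Theorem~A, the number $m(i\theta)$ is purely imaginary, so we can define real numbers $y_n$ by
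\[
iy_n=i\theta+\tau_n\,m(i\theta).
\]

\begin{lemma}\label{LEM:TRACE}
If $\delta$ is small enough, then for each $n\ge0$ there is $\omega_n\in\HH$ with
\[
|\omega_n-iy_n|\le\frac{r_n}4,\qquad\tau_n|m_n(\omega_n)-m(i\theta)|\le\frac{r_n}4,\qquad\tau_nQ_n(\omega_n)\le1 .
\]
\end{lemma}

\begin{proof}
Let $x_n=\xi^32^{-12n}\sqrt b$, where $\xi\in(0,1)$ is an absolute constant to be chosen. By \eqref{EQ:SCALES}, if $\delta$ is small in terms of $\xi$, then $x_{n+1}^2\ge64\epsilon_n$ and $\epsilon_n/x_n\le\xi r_n$ for all $n$.

Each measure $\nu_j$ has mass one per period, and $\tau_j\le2$. So Lemma~\ref{LEM:CUBE} applies to $\tilde K=K_j$ with $M=1$ and $\ell=32$. It gives
\[
b\,|m'(x+i\theta)|\le C\,2^j\,(b/x^2)^{1/3}\qquad\text{for }x_{j+1}\le x\le x_j,
\]
with $C$ absolute. Integrating, and summing over $j\ge n$,
\[
b\,|m(x_n+i\theta)-m(i\theta)|\le C\sum_{j\ge n}2^j(bx_j)^{1/3}\le C\xi r_n .
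\]
Let $\omega_n$ be the image of $x_n+i\theta$ under the map of Proposition~\ref{PROP:SUB} for $\tilde K=K_n$. By \eqref{EQ:SUB}, the first two quantities in the lemma are at most $C\xi r_n$, and we choose $\xi$ so that $C\xi\le1/4$. The third bound is in \eqref{EQ:THREE}.
\end{proof}

\begin{lemma}\label{LEM:INDUCTION}
If $\delta$ is small enough, then $(y_n-r_n,y_n+r_n)$ is a gap of $\nu_n$ for every $n\ge0$.
\end{lemma}

\begin{proof}
The measure $\nu_0$ consists of unit atoms at the points $\theta'\in\pi/2+\pi\Z$. Since $Q_0(\omega_0)\le1/b$, each of them has $|\omega_0-i\theta'|\ge\sqrt b=2r_0$. So $|y_0-\theta'|\ge r_0$, which is the case $n=0$.

Assume the claim for $n$. Let $w$ lie on the segment from $iy_n$ to $\omega_n$, and let $\theta'\in\Supp(\nu_n)$. Then $|w-i\theta'|\ge3r_n/4$, and so $|\omega_n-i\theta'|\le\frac43|w-i\theta'|$. Hence on this segment
\[
|m_n'|\le Q_n\le q:=2/\tau_n .
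\]
Together with Lemma~\ref{LEM:TRACE}, this gives $\tau_n|m_n(iy_n)-m(i\theta)|\le r_n$.

We apply Proposition~\ref{PROP:PERSIST} to the pair $(K_n,K_{n+1})$, with $y=y_n$, $r=r_n$, $R=N^{n+1}$, and $a=\min(1,10\sqrt b)$. Condition \eqref{EQ:GAP} holds because $t_nq\le2\delta$. By \eqref{EQ:SCALES},
\[
qr_n^2\le1,\qquad\frac{\epsilon_n}{r_n^2}\le4\delta\,(64N^{-d})^n,\qquad\frac{r_n}{aR}\ge\frac{(8N)^{-n}}{20N}.
\]
Our choice of $N$ ensures that $(64N^{-d})^{9/8}\le(8N)^{-D}$. So \eqref{EQ:SMALL} holds for every $n$ once $\delta$ is small in terms of $d$.

We obtain a gap of $\nu_{n+1}$ of radius $r_n/5$ about the point $y'$ given by $iy'=iy_n-t_nm_n(iy_n)$. Since $iy_{n+1}=iy_n-t_nm(i\theta)$, we have $|y'-y_{n+1}|\le\delta r_n$. This gap therefore contains the interval of radius $r_{n+1}=r_n/8$ about $y_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem D]
First let $b=2$. If $\rho_\beta$ had a zero, Lemma~\ref{LEM:TRACE} would give a point $\omega_0$ with $\re\omega_0<1$ and $Q_0(\omega_0)\le1/2$. But \eqref{EQ:CAUCHY} gives $Q_0(\omega_0)\ge\tanh1>1/2$. So $m^*=2\pi\rho_\beta(0)>0$ when $b=2$. Consequently $b\le2$ for all $\beta\le\beta_c$, and the lemmas above apply.

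Now let $0<\beta\le\beta_c$, and suppose that $\rho_\beta(2\theta)=0$ with $|\theta|\le\pi/2$. By Lemma~\ref{LEM:INDUCTION} and Proposition~\ref{PROP:ARC},
\[
2\dist(y_n,\pi\Z)<\phi_e(K_n)\qquad\text{for all }n.
\]
Since $y_n\to\theta$, the limit \eqref{EQ:EDGE} gives $|2\theta|\le\phi_e(\beta)$.

Conversely, for $\beta<\beta_c$ the continuous function $\rho_\beta$ vanishes on $[-\phi_e(\beta),\phi_e(\beta)]$ by Theorem~B. At $\beta_c$ this interval is $\{0\}$, and $\rho_{\beta_c}(0)=0$ by the joint continuity in Theorem~A. With Theorem~B this proves (III). Statements (I) and (II) follow from Theorems~A and~C.
\end{proof}

\appendix

\section{Two Zero-Free Regions}\label{SEC:APP}

The first lemma is the usual polymer estimate for the high-temperature expansion; compare \cite{GK}.

\begin{lemma}\label{LEM:HIGHT}
Suppose that a finite ferromagnet has $\sum_vK_{uv}\le b$ for all $u$. Then every zero $h=i\theta$ of its partition function satisfies $|\cos\theta|\le5\sqrt b$.
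\end{lemma}

\begin{proof}
Let $|\cos\theta|>5\sqrt b$. Up to a nonzero factor, $Z_V$ equals
\[
\Xi_V=\sum_F(i\tan\theta)^{|\partial F|}\prod_{\{u,v\}\in F}\tanh K_{uv},
\]
where $F$ runs over sets of edges in $V$, and $\partial F$ is the set of vertices of odd degree. We show by induction on $|V|$ that $|\Xi_V|\ge\frac12|\Xi_{V\setminus\{u\}}|>0$ for all $u\in V$.

A connected set of $j$ edges that touches $u$ is the image of a rooted plane tree with $j$ edges, and there are at most $4^j$ such trees. So the sum of $\prod\tanh K_{uv}$ over these sets is at most $(4b)^j$. Each of them has at most $j$ vertices other than $u$, and at most $2j$ vertices of odd degree. Splitting off the component of $u$ in $F$ and using the induction hypothesis,
\[
\Big|\frac{\Xi_V}{\Xi_{V\setminus\{u\}}}-1\Big|\le\sum_{j\ge1}\Big(\frac{8b}{\cos^2\theta}\Big)^j\le\frac12 .\qedhere
\]
\end{proof}

The second lemma uses the random-cluster representation; see \cite{Grimmett}. We need the following special case of \cite[Theorem 1.5]{Hutchcroft}.

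\begin{hutch}
Let $J$ be an interaction, possibly of infinite range, and let $\beta<\beta_c$. In the infinite-volume random-cluster model associated with the Ising couplings $\beta J$, the number of vertices in the cluster of the origin has an exponential tail.
\end{hutch}

\begin{lemma}\label{LEM:SUBCRITICAL}
If $\beta<\beta_c$, there is $\theta_*>0$ such that $Z_V(i\theta)\ne0$ for all finite $V\subset\Z^d$ and all $|\theta|\le\theta_*$.
\end{lemma}

\begin{proof}
Let $\mathbb E_V$ denote expectation for the free random-cluster measure on $V$, and let $\mathcal C$ be the cluster of a given $u\in V$. By monotonicity in the volume and Hutchcroft's Theorem, there are $\lambda>0$ and $B<\infty$ with $\mathbb E_V[|\mathcal C|^2e^{\lambda|\mathcal C|}]\le B$ for all $V$ and $u$. The Edwards--Sokal coupling gives
\[
\psi_V:=\frac{Z_V(i\theta)}{Z_V(0)}=\mathbb E_V\Big[\prod_{\text{clusters }\mathcal C'}\cos(\theta|\mathcal C'|)\Big].
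\]
Couple the measures on $V$ and on $V\setminus\{u\}$ monotonically, one edge at a time, revealing the edges that touch the cluster $\mathcal C$ of $u$ in the larger configuration. At the end, all edges leaving $\mathcal C$ are closed in both configurations. So both have the free measure as their conditional law on $V\setminus\mathcal C$. In both, the product of cosines over the clusters inside $\mathcal C$ lies in $[1-\theta^2|\mathcal C|^2/2,\,1]$. Hence
\[
|\psi_V-\psi_{V\setminus\{u\}}|\le\theta^2\,\mathbb E_V\big[\,|\mathcal C|^2\,|\psi_{V\setminus\mathcal C}|\,\big].
\]
Let $\theta^2B\le1-e^{-\lambda}$. We claim that $\psi_V\ge e^{-\lambda}\psi_{V\setminus\{u\}}>0$. If this holds for all smaller sets, then $0<\psi_{V\setminus\mathcal C}\le e^{\lambda|\mathcal C|}\psi_{V\setminus\{u\}}$. The right side above is then at most $(1-e^{-\lambda})\psi_{V\setminus\{u\}}$, and the claim follows by induction.
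\end{proof}

\end{document}
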